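\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\diam}{\operatorname{diam}}

\title{On the Complexity of the Union of Fat Objects\\ in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the union of $n$ fat convex objects in $\R^3$, of arbitrary
sizes and constant description complexity, has complexity $O(n^{2+\eps})$ for
every $\eps>0$. This is tight up to the $\eps$, and confirms the conjecture
recorded as Problem~4 of The Open Problems Project. The same bound holds for
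locally fat objects that need not be convex, for cones, tori and other
volumes swept by fat bodies, and for the number of triple contacts on the
union of moving fat objects in the plane. The proof uses lists that resemble the candidate sets
that Har-Peled and Raichel introduced for randomly weighted Voronoi diagrams.
\end{abstract}

\section{Introduction}

The \emph{union} of a family of geometric objects is a basic structure in
computational geometry. Its complement is the free space of a motion planning
problem, and its combinatorial complexity governs the size of many range
searching structures \cite{APS08}. For $n$ simply shaped objects, this
complexity can be $\Theta(n^2)$ in the plane and $\Theta(n^3)$ in space. The
standard examples are grids of thin strips and of thin plates. One therefore
expects to save a factor of about $n$ when the objects are \emph{fat}.

\paragraph{Fat objects in the plane.}
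In the plane this expectation is correct. Near linear bounds were proved by
Matou\v{s}ek et al.~\cite{MPSSW94} for fat triangles, by Efrat and
Sharir~\cite{ES00} for fat convex objects, and by de~Berg~\cite{dB08} and
Aronov et al.~\cite{ABES14} for the larger class of locally fat objects.

\paragraph{Fat objects in space.}
The conjecture that the union of fat objects in $\R^3$ has near quadratic
complexity is Problem~4 of The Open Problems Project~\cite{TOPP}; see also
\cite{APS08}. Bounds of $O(n^{2+\eps})$ have been obtained for one class at a
time. Agarwal and Sharir~\cite{AS00} treated convex objects of similar sizes
and bounded curvature. Aronov et al.~\cite{AEKS06} treated $\kappa$-round
objects, in which every boundary point lies on a large inscribed ball. Among
polyhedra, Pach et al.~\cite{PSS03} treated fat dihedral wedges and congruent
cubes, and Ezra and Sharir~\cite{ES09} treated arbitrary fat tetrahedra. The
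same bound is known for cylinders~\cite{AS00,Ez11}. For general fat convex
objects we know of no earlier bound of the form $O(n^{3-c})$, with $c>0$.

\paragraph{Technical challenges with curved edges.}
A round object cuts a long chord from every line that meets its boundary
transversally. Such objects behave locally like regions above or below graphs
of functions, so bounds on envelopes apply. This fails near a sharp edge,
where chords are arbitrarily short. For tetrahedra, Ezra and Sharir divide
space until the objects look like dihedral wedges, and then use a theorem
of~\cite{PSS03} that relies on the faces being flat. A general fat object may
have sharp edges and curved faces together. Moreover, a vertex of the union
can be at three unrelated distances from the edges of its three objects, so
there is no common scale at which to study the union.

\subsection*{Our Results.}

We show that the union of $n$ objects of constant description complexity in
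$\R^3$ has complexity $O(n^{2+\eps})$, provided that each object is \emph{fat
off a curve}. Informally, the object must fill a constant fraction of every
ball that is centered in it and avoids a certain curve; see
Definition~\ref{def:fat}. The class includes
\begin{itemize}
\item[(i)] all fat convex objects, which settles the conjecture;
\item[(ii)] all locally fat objects; and
\item[(iii)] volumes swept by a fat convex body, such as cylinders, infinite
circular cones and solid tori, with arbitrary radii and angles.
\end{itemize}
We also obtain a near quadratic bound for fat convex objects that move and
deform in the plane.

\paragraph{Significance of results.}
The bound is nearly optimal, since a union of balls can already have quadratic
complexity. One argument now covers all the three-dimensional classes listed
above. The assumption on the description complexity is necessary. Indeed,
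Aronov et al.~\cite{ACDG17} constructed $n$ translates of a convex body whose
union has $\Theta(n^3)$ holes, and an affine map makes that body fat.

\paragraph{Outline of technique.}
Har-Peled and Raichel~\cite{HR15} localize a weighted Voronoi diagram as
follows. The sites that matter at a point are among its \emph{candidates},
which are the sites that beat a prefix of a random ordering there. An overlay
of Voronoi cells of prefixes cuts the plane into few regions with few
candidates each, and the regions are then handled separately. Like them, we
use the Voronoi diagram of a random prefix. Our input is not random, so one overlay shrinks the candidate sets only
by a constant factor, and we recurse.
\begin{itemize}
\item[(A)] \textbf{Thickness as a weight.} We cut the relevant part of each
boundary into graphs of Lipschitz functions. By fatness, the vertical
thickness of the object over a point $p$ is at least proportional to the
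distance from $p$ to a planar curve, which for a convex object is essentially
its silhouette. This distance is the \emph{weight} of the graph at $p$.

\item[(B)] \textbf{Candidates inside a layer.} Consider a layer of space that
is thinner than some of the objects. Of those objects, only the ones on an
upper or a lower envelope can contribute to the union in the layer. For the
remaining objects, the Voronoi diagram of a random prefix of their curves
gives a lower bound on all the weights, apart from those of a few candidates.
We overlay these three planar diagrams.

\item[(C)] \textbf{Getting into a layer.} Slide a vertex horizontally to the
vertical wall over a reference curve. By the Lipschitz property, it lands
close to the traces of its three graphs on the wall. If it also lands close to
the trace of a graph from a random prefix, then it lies in one of a few
layers. Otherwise all three of its graphs are candidates in a diagram on the
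wall, which is only two-dimensional.
\end{itemize}
Space itself is never decomposed, and this is why the exponent is two. Step (C)
is the main new ingredient. Choosing a transversal direction, and viewing
thick objects as functions, goes back to \cite{AS00,AEKS06}. Reclassifying
objects from narrow to wide during a recursion is borrowed from
\cite{ES09,Ez11}. The sampling argument that bounds the candidate lists is the
standard one \cite{HW87,CS89}.

\paragraph{Organization.}
Section~\ref{sec:prelim} has the definitions and the tools we cite.
Section~\ref{sec:sheets} proves the bound for weighted graphs, and
Section~\ref{sec:cut} converts fat objects into such graphs. The main theorem
and its applications are in Section~\ref{sec:result}.
Appendix~\ref{app:random} treats randomly thickened triangles, which are not
fat.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $\dist(p,X)$ for the Euclidean distance from a point to a set, and
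$B(v,\rho)$ for a closed ball. A set has \emph{constant complexity} if it is
defined by a Boolean combination of $O(1)$ polynomial inequalities of degree
$O(1)$, with arbitrary real coefficients. A function has constant complexity
if its graph does. A partial function takes the value $\infty$ outside its
domain. A \emph{curve} is any set of constant complexity and dimension at most
one, so it consists of $O(1)$ points and arcs.

We use the following standard facts \cite{BPR06}. A set defined from sets of
constant complexity by a first-order formula of constant length has constant
complexity. Any $O(1)$ such sets have a common cylindrical decomposition into
$O(1)$ cells of constant complexity. A bivariate function of constant
complexity is $C^1$ outside a curve. The boundary of a set of constant
complexity in $\R^3$ is a $C^1$ surface outside a curve.

\paragraph{Unions.}
An \emph{object} is a closed subset of $\R^3$ of constant complexity. Three
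objects of a family form an \emph{exposed triple} if some point lies on the
boundaries of all three, and in no other object of the family.

\begin{remark}\label{rem:gp}
The complexity of a union is the number of vertices, edges and faces on its
boundary. As is customary, we measure it for objects in general position. In
particular, no four boundaries meet, and any three meet in $O(1)$ points.
There are only $O(n^2)$ vertices defined by one or two objects, so the
complexity is $O(n^2+X)$, where $X$ is the number of exposed triples; see
\cite{SA95,APS08}. Our bound on $X$ does not need general position.
\end{remark}

\subsection{Fatness}

A compact convex set $K$ is \emph{$\alpha$-fat} if it contains a ball of radius
$\alpha\diam(K)$. We work with a more permissive notion.

\begin{defn}\label{def:fat}
An object $K$ is \emph{$\gamma$-fat off a curve} if there is a nonempty curve
$\Gamma\subset\R^3$ with the following property. For every $v\in K$ and every
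$0<\rho<\dist(v,\Gamma)$, the connected component of $K\cap B(v,\rho)$ that
contains $v$ has volume at least $\gamma\rho^3$.
\end{defn}

\subsection{Overlays and nets}

The \emph{minimization diagram} of a family of bivariate functions subdivides
the plane according to which functions attain the minimum.

\begin{theorem}[Agarwal, Schwarzkopf and Sharir \cite{ASS96}]\label{thm:overlay}
Consider two families with a total of $k$ bivariate functions of constant
complexity, in general position. For every $\delta>0$, the overlay of their
minimization diagrams has complexity $O(k^{2+\delta})$.
\end{theorem}

\begin{theorem}[Haussler and Welzl \cite{HW87}]\label{thm:net}
Consider a set system of constant VC-dimension on a finite set $F$, and let
$r\ge2$. With positive probability, a random sample of
$\min\{|F|,O(r\log r)\}$ elements meets every set of the system that has more
than $|F|/r$ elements.
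\end{theorem}

\section{Bounding the number of vertices of weighted sheets}\label{sec:sheets}

Fix constants $\Lambda,\eta>0$. A point of $\R^3$ is written as $(p,z)$, with
$p\in\R^2$.

\begin{defn}
A \emph{sheet} $\sigma$ consists of the following data, all of constant
complexity:
\begin{itemize}
\item a $\Lambda$-Lipschitz function $f_\sigma:\R^2\to\R$;
\item a nonempty closed curve $\Sigma_\sigma\subset\R^2$;
\item a domain $D_\sigma\subseteq\R^2\setminus\Sigma_\sigma$; and
\item a sign $s_\sigma\in\{+1,-1\}$.
\end{itemize}
Its \emph{weight} at $p\in\R^2$ is $\omega_\sigma(p)=\dist(p,\Sigma_\sigma)$,
which is positive on $D_\sigma$. A point $(p,z)$ \emph{lies on} $\sigma$ if
$p\in D_\sigma$ and $z=f_\sigma(p)$. The \emph{body} of $\sigma$ is
\[
 \bigl\{(p,z) \;:\; p\in D_\sigma,\quad
 0<s_\sigma\,(f_\sigma(p)-z)<\eta\,\omega_\sigma(p)\bigr\}.
\]
A \emph{vertex} of a family of sheets is a point that lies on exactly three of
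the sheets, and in none of the bodies.
\end{defn}

Fix a family of $n$ sheets. For each triple of sheets that has a vertex, keep
one such vertex. From now on only these finitely many vertices are considered.

\subsection{Candidate sets}

Order a family of functions randomly, and fix a prefix of the ordering. The
\emph{candidates} of a point $p$ are the functions that would be a new prefix
minimum at $p$ if they came next. The next lemma groups points so that each
group has few candidates, for three families at once.

\begin{lemma}\label{lem:cand}
Let $F_1,F_2,F_3$ be finite families of partial bivariate functions of constant
complexity. Let $Q\subset\R^2$ be finite, and let $\delta>0$ and $r\ge2$. Then
$Q$ can be partitioned into at most $Ar^{2+\delta}$ classes with the following
property. For each class and each nonempty $F_i$, there are a \emph{leader}
$g\in F_i$ and a \emph{list} $L\subseteq F_i$, with $|L|\le|F_i|/r$, such that
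\[
 f\in F_i,\quad p \text{ in the class},\quad f(p)<g(p)
 \qquad\Longrightarrow\qquad f\in L .
\]
The constant $A$ depends only on $\delta$ and on the complexity of the
functions.
\end{lemma}

An empty family has an empty list and no leader.

\begin{proof}
We first pass to continuous total functions in general position. We may change
the functions in any way that preserves the finitely many strict inequalities
$f(p)<g(p)$ with $p\in Q$. Split the domain of $f$ into $O(1)$ cells on which
$f$ is continuous. In each cell keep a compact subset that contains its points
of $Q$, by intersecting the cell with a large disk and removing a small open
neighborhood of its frontier. Let $C$ be the union of these subsets, and
replace $f$ by
\[
 p\;\mapsto\;\min\Bigl\{M,\ \min_{q\in C}\bigl(f(q)+M'\|p-q\|\bigr)\Bigr\}.
\]
Here $M$ exceeds every finite value that any of the functions takes on $Q$. The
new function is continuous, and its complexity does not depend on $M$ or $M'$.
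As $M'\to\infty$, its value at $p\in Q$ tends to $f(p)$ if $f(p)$ is finite,
and to $M$ otherwise. Take $M'$ large, and then translate each graph by a tiny
generic vector.

For a planar set $\Delta$ and a function $g$, both of constant complexity, let
\[
 L_i(\Delta,g)=\{f\in F_i \;:\; f(p)<g(p)\text{ for some }p\in\Delta\}.
\]
Membership in this set is a first-order condition of constant length on the
coefficients of $f$, $g$ and $\Delta$. Hence these sets form a system of
constant VC-dimension. By Theorem~\ref{thm:net}, we can fix a prefix $P_i$ of
a random ordering of $F_i$, of length $O(r\log r)$, that meets every such set
of size more than $|F_i|/r$.

Overlay the minimization diagrams of $P_1$, $P_2$ and $P_3$. Every vertex of
this overlay occurs in the overlay of two of them. Theorem~\ref{thm:overlay},
applied with $\delta/2$, thus bounds the complexity by $O(r^{2+\delta})$. The
vertical decomposition of the overlay has $O(r^{2+\delta})$ cells of all
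dimensions, each of constant complexity. The classes are the intersections of
$Q$ with these cells. On a cell $\Delta$, a single function $g\in P_i$ attains
the minimum of $P_i$ throughout. Take $g$ as the leader and $L_i(\Delta,g)$ as
the list. This list is disjoint from $P_i$, so its size is at most $|F_i|/r$.
\end{proof}

\subsection{Getting into a layer}

Fix $\delta>0$. The constants $r\ge2$ and $R\ge4$ will be chosen in
Section~\ref{sec:rec}.

\begin{defn}
A \emph{subproblem} is a triple $(\sigma_0,W,N)$. Here $\sigma_0$ is any sheet,
called the \emph{reference}, and $W$ and $N$ are disjoint sets of sheets,
called \emph{wide} and \emph{narrow}. The \emph{size} of the subproblem is
$|W|+R|N|$. A vertex $(p,z)$ \emph{belongs} to the subproblem if
\begin{itemize}
\item[(i)] its three sheets are in $W\cup N$, and
\item[(ii)] each of its sheets $\sigma\in W$ satisfies
$\omega_\sigma(p)\ge\omega_{\sigma_0}(p)$.
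\end{itemize}
\end{defn}

Fix a subproblem of size at most $m$, and put $t(p)=\omega_{\sigma_0}(p)$. Let
$\pi(p)$ be the lexicographically smallest among the points of
$\Sigma_{\sigma_0}$ nearest to $p$, so that $\|p-\pi(p)\|=t(p)$. Let
$J=\lceil4\Lambda/\eta\rceil$. For a sheet $\tau$ and $j\in\{1,\dots,J\}$,
consider the interval
\[
 I_{\tau,j}(p)=f_\tau(\pi(p))
   +t(p)\cdot\bigl[-\Lambda+(j-1)\eta/2,\;-\Lambda+j\eta/2\bigr].
\]
The set $\{(p,z): z\in I_{\tau,j}(p)\}$ is a \emph{layer}. Its thickness over
$p$ is $\eta\, t(p)/2$. The $J$ layers of $\tau$ cover all points with
$|z-f_\tau(\pi(p))|\le\Lambda t(p)$.

\begin{remark}
Every function to which we apply Lemma~\ref{lem:cand} is defined by a fixed
formula from at most three of the original sheets and some real numbers. So
one constant $A$ serves throughout. It does not depend on $r$, on $R$, or on
the depth of the recursion.
\end{remark}

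\begin{lemma}\label{lem:trace}
There are at most $Ar^{2+\delta}$ subproblems of size at most $m/r$, and at most
$2JAr^{2+\delta}$ layers, with the following property. Every vertex belonging
to $(\sigma_0,W,N)$ belongs to one of these subproblems, or lies in one of
these layers.
\end{lemma}

\begin{proof}
Parameterize the points and arcs of $\Sigma_{\sigma_0}$ by disjoint subsets of
$\R$. This gives a map $\xi$ of constant complexity from a subset of $\R$ onto
$\Sigma_{\sigma_0}$. For a sheet $\sigma$, define
\[
 \psi_\sigma(\lambda,z)=\bigl|z-f_\sigma(\xi(\lambda))\bigr| .
\]
This is the vertical distance to the trace of $f_\sigma$ on the wall
$\Sigma_{\sigma_0}\times\R$. To each vertex $v=(p,z)$ of the subproblem assign
a point $q_v=(\lambda,z)$ with $\xi(\lambda)=\pi(p)$. If $v$ lies on $\sigma$,
then
\begin{equation}\label{eq:trace}
 \psi_\sigma(q_v)=\bigl|f_\sigma(p)-f_\sigma(\pi(p))\bigr|\le\Lambda\,t(p).
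\end{equation}

Apply Lemma~\ref{lem:cand}, with parameter $r$, to the points $q_v$ and the two
families $\{\psi_\sigma:\sigma\in W\}$ and $\{\psi_\sigma:\sigma\in N\}$. We
identify each function with its sheet. Consider a class with lists $L_W$ and
$L_N$, and a vertex $v=(p,z)$ with $q_v$ in this class.

If a leader $\tau$ of the class has $\psi_\tau(q_v)\le\Lambda t(p)$, then $v$
lies in one of the $J$ layers of $\tau$. A class has at most two leaders, which
gives the stated number of layers.

Otherwise, by \eqref{eq:trace}, each sheet of $v$ has a strictly smaller value
at $q_v$ than the leader of its family, and so it is in the list of that
family. Thus $v$ belongs to $(\sigma_0,L_W,L_N)$, whose size is at most $m/r$.
\end{proof}

\subsection{Splitting a layer}

\begin{lemma}\label{lem:layer}
Fix a layer. There are at most $2AR^{2+\delta}$ subproblems of size at most
$2m/R$ with the following property. Among the vertices that belong to
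$(\sigma_0,W,N)$ and lie in the layer, all but at most $2AR^{2+\delta}m^2$
belong to one of these subproblems.
\end{lemma}

\begin{proof}
Let $I(p)$ be the interval of the layer over $p$. Split $W$ by sign into $W^+$
and $W^-$. For $\sigma\in W$, define
\[
 \varphi_\sigma(p)=
 \begin{cases}
  -s_\sigma f_\sigma(p) & \text{if } p\in D_\sigma,\
     \omega_\sigma(p)\ge t(p),\text{ and } f_\sigma(p)\in I(p),\\
  \infty & \text{otherwise.}
 \end{cases}
\]
Let $v=(p,z)$ be a vertex of the subproblem that lies in the layer. We claim
that for every $\sigma\in W$,
\begin{equation}\label{eq:env}
 \varphi_\sigma(p)\ge-s_\sigma z,
 \quad\text{with equality if and only if $v$ lies on $\sigma$.}
\end{equation}
Suppose that $\varphi_\sigma(p)<-s_\sigma z$. Then $\varphi_\sigma(p)$ is
finite, so $p\in D_\sigma$, and both $f_\sigma(p)$ and $z$ are in $I(p)$. Hence
\[
 0<s_\sigma(f_\sigma(p)-z)\le\eta\,t(p)/2<\eta\,\omega_\sigma(p).
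\]
This puts $v$ in the body of $\sigma$, which is impossible for a vertex. If
equality holds in \eqref{eq:env}, then $p\in D_\sigma$ and $f_\sigma(p)=z$, so
$v$ lies on $\sigma$. Conversely, suppose that $v$ lies on $\sigma$. Then
$f_\sigma(p)=z\in I(p)$, and $\omega_\sigma(p)\ge t(p)$ because $v$ belongs to
the subproblem. So equality holds, and the claim is proved.

Apply Lemma~\ref{lem:cand}, with parameter $R$, to the projections $p$ of these
vertices and the three families
\[
 \{\varphi_\sigma:\sigma\in W^+\},\qquad
 \{\varphi_\sigma:\sigma\in W^-\},\qquad
 \{\omega_\sigma:\sigma\in N\}.
\]
Fix a class, with leaders $\tau^+,\tau^-,\tau^N$ and lists $L^+,L^-,L^N$. Set
aside the vertices that lie on $\tau^+$ or on $\tau^-$. A vertex on a given
sheet is determined by its other two sheets, so at most $2m^2$ vertices are set
aside for this class.

Let $v=(p,z)$ be any other vertex of the class. By \eqref{eq:env}, each wide
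sheet of $v$ has a strictly smaller value at $p$ than the leader of its sign.
It is therefore in $L^+\cup L^-$. Each narrow sheet $\sigma$ of $v$ is in $L^N$
or satisfies $\omega_\sigma(p)\ge\omega_{\tau^N}(p)$. Let $\sigma'$ be whichever
of $\sigma_0$ and $\tau^N$ has the smaller weight at $p$, with
$\sigma'=\sigma_0$ if $N$ is empty. Then $v$ belongs to
\[
 \bigl(\sigma',\;\; L^+\cup L^-\cup(N\setminus L^N),\;\; L^N\bigr).
\]
There are two choices of $\sigma'$ for each class. The size of this subproblem
is at most
\[
 |W|/R+|N|+R\cdot|N|/R\;\le\;2m/R. \qedhere
\]
\end{proof}

The sheets of $N\setminus L^N$ become wide without being reduced in number. The
factor $R$ in the definition of size pays for this.

\subsection{Solving the recurrence}\label{sec:rec}

\begin{theorem}\label{thm:sheets}
For every $\eps>0$, the number of triples that have a vertex in a family of $n$
sheets is $O(n^{2+\eps})$. The constant depends on $\eps$, on $\Lambda/\eta$,
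and on the complexity of the sheets.
\end{theorem}

\begin{proof}
Let $\delta=\eps/2$. Let $T(m)$ be the largest number of vertices belonging to
a subproblem of size at most $m$, so that $T(m)=0$ for $m<3$. Apply
Lemma~\ref{lem:trace}, and then apply Lemma~\ref{lem:layer} to each of the
resulting layers. With $H=4JA^2(rR)^{2+\delta}$, this gives
\[
 T(m)\le Ar^{2+\delta}\,T(m/r)+H\,T(2m/R)+Hm^2 .
\]
First choose $r$ so that $Ar^{-\delta}\le1/3$. Then choose $R$ so that
\[
 H\,(2/R)^{2+\eps}=2^{4+\eps}JA^2\,r^{2+\delta}R^{-\delta}\le1/3 .
\]
We claim that $T(m)\le3Hm^{2+\eps}$. Both recursive arguments are at most
$m/2$, so we may assume the claim for them. For $m\ge3$, each of the three
terms of the recurrence is then at most $Hm^{2+\eps}$, which proves the claim.

Finally, take an arbitrary reference and declare all sheets narrow. Every
vertex belongs to this subproblem, and its size is $Rn=O(n)$.
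\end{proof}

\section{Cutting a fat object into sheets}\label{sec:cut}

This is the only place where the proof of the main theorem uses fatness.

\begin{lemma}\label{lem:cut}
Let $K$ be an object that is $\gamma$-fat off a curve. Let $u$ be a unit vector,
taken as the vertical direction, and let $c\in(0,1]$. There are a curve
$Z\subset\R^3$ and $O(1)$ sheets, with $\Lambda=\sqrt2/c$ and
$\eta=\gamma/(2\pi)$, such that the following hold.
\begin{itemize}
\item[(i)] Every point on a sheet is on $\partial K$, no point lies on two of
the sheets, and all the bodies are in the interior of $K$.
\item[(ii)] Near every $v\in\partial K\setminus Z$, the boundary is a $C^1$
surface. If its unit normal $\nu$ at $v$ satisfies $|\nu\cdot u|\ge c$, then
$v$ lies on a sheet.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The cells.} Take a cylindrical decomposition for $K$. Over each open
planar cell, $\partial K$ is a union of $O(1)$ graphs of continuous functions
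$f_1<\dots<f_k$. Each open band between consecutive graphs, and each unbounded
band, is contained in $K$ or disjoint from it. Refine the planar decomposition
so that every open cell $D$ has the following properties.
\begin{itemize}
\item[(a)] $D$ avoids the projection of the curve $\Gamma$ of
Definition~\ref{def:fat}, and all the $f_j$ are $C^1$ on $D$.
\item[(b)] Each of the conditions $\|\nabla f_j\|\le1/c$ and
$\|\nabla(f_{j+1}-f_j)\|\le\eta$ holds everywhere on $D$ or nowhere on $D$.
\item[(c)] $D=\{(x,y): a<x<b,\ g^-(x)<y<g^+(x)\}$, where each of $g^-,g^+$ is
continuous and monotone, or is infinite.
\end{itemize}
There are still $O(1)$ cells of constant complexity. Let $\Sigma$ be the
complement of the union of the open cells. It is a nonempty closed curve that
contains the projection of $\Gamma$.

Each graph lies on $\partial K$, so at least one of its two adjacent bands is
disjoint from $K$. They cannot both be disjoint from $K$, since then $K$ would
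have volume zero in a small ball around a point of the graph. So exactly one
adjacent band is contained in $K$.

\smallskip\noindent
\emph{The thickness.} Let $h(p)>0$ be the height, over $p\in D$, of a band
contained in $K$. We claim that
\begin{equation}\label{eq:thick}
 h(p)\ge\eta\,\dist(p,\Sigma).
\end{equation}
This is clear for an unbounded band. For a bounded band, suppose that it fails,
and choose $\rho<\dist(p,\Sigma)$ with $h(p)<\eta\rho$. The closed disk $U$ of
radius $\rho$ around $p$ lies in $D$. By (b), there are two cases.

Suppose that $\|\nabla h\|>\eta$ on $D$. The function
$q\mapsto h(q)+\eta\|q-p\|$ is larger than $\eta\rho$ on $\partial U$, and is
smaller than $\eta\rho$ at $p$. So it attains its minimum over $U$ at an
interior point $q$. At that point $\|\nabla h(q)\|\le\eta$, a contradiction.

Suppose that $\|\nabla h\|\le\eta$ on $D$. Then $h<2\eta\rho$ on $U$, so the
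closed band over $U$ has volume less than $2\pi\eta\rho^3=\gamma\rho^3$. Let $v$
be a point of the band over $p$. Both neighboring bands are disjoint from $K$,
so the component of $K\cap B(v,\rho)$ containing $v$ lies in this closed band.
As $\rho<\dist(p,\Sigma)\le\dist(v,\Gamma)$, this contradicts
Definition~\ref{def:fat}. This proves \eqref{eq:thick}.

\smallskip\noindent
\emph{The Lipschitz extension.} Any two points $(x_1,y_1),(x_2,y_2)\in D$ are
joined in $D$ by a path that is monotone in both coordinates. This is clear if
$x_1=x_2$, so by symmetry assume that $x_1<x_2$ and $y_1\le y_2$. Let $\ell$ be
the linear function on $[x_1,x_2]$ whose graph joins the two points. For small
$\zeta>0$, take the graph of
\[
 \min\bigl\{g^+-\zeta,\ \max\{g^-+\zeta,\ \ell\}\bigr\}.
\]
If $g^-$ is decreasing, then $g^-+\zeta\le y_1$ on $[x_1,x_2]$, and this term has
no effect. If $g^+$ is decreasing, then $g^+-\zeta\ge y_2$ there, and this term
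has no effect. All the remaining terms are nondecreasing, so the path is
monotone.

The length of such a path is at most $\sqrt2$ times the distance between its
endpoints. Hence a function $f=f_j$ with $\|\nabla f\|\le1/c$ on $D$ is
$\Lambda$-Lipschitz on $D$. McShane's formula \cite{Mc34},
\[
 \tilde f(p)=\inf_{q\in D}\bigl(f(q)+\Lambda\|p-q\|\bigr),
\]
extends it to a $\Lambda$-Lipschitz function on $\R^2$ of constant complexity.

\smallskip\noindent
\emph{The sheets.} For each such pair $(D,f)$, form the sheet with function
$\tilde f$, curve $\Sigma$ and domain $D$. Its sign is $+1$ if the band below
the graph is in $K$, and $-1$ otherwise. By \eqref{eq:thick}, its body is inside
an open band contained in $K$. Property (i) follows.

Let $Z$ consist of a curve outside which $\partial K$ is a $C^1$ surface,
together with all other points of $\partial K$ that project into $\Sigma$ and
have $\nu\cdot u\ne0$. The projection is a local diffeomorphism at the latter
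points, so they too form a curve. A point $v$ as in (ii) projects into an open
cell. It lies on a graph whose gradient there has norm at most $1/c$. By (b),
that graph gave rise to a sheet.
\end{proof}

\section{The Result and Applications}\label{sec:result}

\subsection{The result}

\begin{theorem}\label{thm:main}
Consider $n$ objects of constant complexity in $\R^3$, each $\gamma$-fat off a
curve. For every $\eps>0$, they have $O(n^{2+\eps})$ exposed triples. In
particular, their union has complexity $O(n^{2+\eps})$. The constant depends
only on $\eps$, on $\gamma$, and on the complexity of the objects and their
curves.
\end{theorem}

\begin{proof}
Fix seven unit vectors, any three of which are linearly independent. By
compactness, there is a constant $c>0$ such that every unit vector $\nu$
satisfies $|\nu\cdot u|<c$ for at most two of these vectors $u$. Apply
Lemma~\ref{lem:cut} to every object, in each of the seven directions.

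For each exposed triple, choose a point $v$ that witnesses it. The triple is
exactly the set of objects containing $v$. Along any one of the $7n$ curves $Z$,
the set of objects containing a point changes $O(n)$ times. So only $O(n^2)$
triples have their witness on one of these curves.

At any other witness $v$, all three boundaries have normals. These rule out at
most six of the seven directions. In a remaining direction,
Lemma~\ref{lem:cut} shows that $v$ lies on exactly one sheet of each of its
three objects. It lies on no other sheet, since it is in no other object. It
lies in no body, since it is in the interior of no object. Thus $v$ is a vertex
of the $O(n)$ sheets for that direction. Different triples of objects give
different triples of sheets. Theorem~\ref{thm:sheets}, applied seven times,
bounds their number by $O(n^{2+\eps})$. The bound on the complexity follows
from Remark~\ref{rem:gp}.
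\end{proof}

\subsection{Applications}

\subsubsection{Convex and locally fat objects}

An object $K$ is \emph{locally $\gamma$-fat} \cite{dB08} if the following holds
for every ball that is centered in $K$ and does not contain $K$. The component
of their intersection that contains the center has at least a $\gamma$ fraction
of the volume of the ball.

\begin{corollary}\label{cor:convex}
For fixed $\alpha,\gamma>0$, the union of $n$ objects of constant complexity in
$\R^3$, each either convex and $\alpha$-fat or locally $\gamma$-fat, has
complexity $O(n^{2+\eps})$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be a single point of $K$. A ball $B(v,\rho)$ with
$\rho<\dist(v,\Gamma)$ does not contain $K$, which settles the locally fat case.
In the convex case $\rho<\diam(K)$. Shrinking $K$ toward $v$ by the factor
$\rho/\diam(K)$ shows that the convex set $K\cap B(v,\rho)$ contains a ball of
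radius $\alpha\rho$. So Theorem~\ref{thm:main} applies.
\end{proof}

\subsubsection{Swept volumes}

A \emph{sweep} is a closed set $\bigcup_\lambda F(\lambda)$, where $\lambda$
ranges over an interval, each $F(\lambda)$ is an $\alpha$-fat convex set or a
point, and $\{(\lambda,x):x\in F(\lambda)\}$ has constant complexity. The body
$F(\lambda)$ may change its size and shape as it moves. Cylinders, infinite
convex circular cones and solid tori are sweeps of balls.

\begin{corollary}
For fixed $\alpha>0$, the union of $n$ sweeps has complexity $O(n^{2+\eps})$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be the curve traced by the lexicographically smallest point of
$F(\lambda)$. If $v\in F(\lambda)$ and $\rho<\dist(v,\Gamma)$, then
$\rho<\diam(F(\lambda))$. As in Corollary~\ref{cor:convex}, the convex set
$F(\lambda)\cap B(v,\rho)$ contains $v$ and a ball of radius $\alpha\rho$.
\end{proof}

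\subsubsection{Moving objects in the plane}

For $\lambda\in[0,1]$, let $F_1(\lambda),\dots,F_n(\lambda)$ be $\alpha$-fat
convex sets in the plane. Suppose that each set
$K_i=\{(x,\lambda):x\in F_i(\lambda)\}$ has constant complexity, and that each
$F_i$ is Lipschitz in the Hausdorff metric. An example is a family of disks
whose centers and radii are polynomials of bounded degree in the time
$\lambda$.

\begin{corollary}
There are $O(n^{2+\eps})$ triples whose boundaries, at some time, pass through a
common point lying in no other set. The bound does not depend on the speeds.
\end{corollary}

\begin{proof}
Such a triple is exposed among $K_1,\dots,K_n$. Stretching the time axis changes
neither the exposed triples nor the complexity of the sets. So we may assume
that the Lipschitz constants are at most $\alpha/2$, and that the time interval
is longer than all the diameters.

Let $\Gamma$ be the space-time curve of the lexicographically smallest point of
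$F_i(\lambda)$. Let $v=(x,\lambda)\in K_i$ and
$\rho<\dist(v,\Gamma)\le\diam(F_i(\lambda))$. Within distance $\rho/2$ of $x$,
the set $F_i(\lambda)$ contains a disk of radius $\alpha\rho/2$. If
$|\lambda'-\lambda|\le\rho/2$, then the support functions of $F_i(\lambda')$ and
$F_i(\lambda)$ differ by at most $\alpha\rho/4$. So $F_i(\lambda')$ contains the
concentric disk of radius $\alpha\rho/4$. These disks form a cylinder of height
at least $\rho/2$ inside $K_i\cap B(v,\rho)$, joined to $v$ by a segment in that
set. Hence $K_i$ is $(\pi\alpha^2/32)$-fat off $\Gamma$, and
Theorem~\ref{thm:main} applies.
\end{proof}

\section{Conclusions}

The union of fat objects of constant complexity in $\R^3$ has near quadratic
complexity. Fatness enters only through inequality~\eqref{eq:thick}, which
bounds thickness from below by the distance to a curve. The rest of the argument
takes place in planar overlays.

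Two questions remain. One is whether the factor $n^\eps$ can be replaced by a
polylogarithmic factor. Our proof incurs it both in Theorem~\ref{thm:overlay}
and in the recursion. The other is whether $O(n^{d-1+\eps})$ holds in $\R^d$ for
$d\ge4$. Our approach would need a version of Lemma~\ref{lem:cand} for functions
of $d-1$ variables, and so a small decomposition of an overlay of minimization
diagrams. See \cite{AES26} for recent work on such decompositions.

\appendix
\section{Triangles expanded by balls of random radii}\label{app:random}

A slightly expanded triangle is a thin plate, so Theorem~\ref{thm:main} does not
apply to it. Agarwal et al.~\cite{AKS21} proved an expected bound of
$O(n^{2+\eps})$ for disjoint triangles expanded by randomly scaled copies of a
convex \emph{polytope}. Sorting by the random weights, as in \cite{HR15}, gives
the same bound for balls.

\begin{lemma}
Expand each of $n$ pairwise disjoint triangles in $\R^3$ by a ball, with the
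radii drawn independently from any one distribution on $(0,\infty)$. The
expected number of exposed triples is $O(n^{2+\eps})$.
\end{lemma}

\begin{proof}
Let $Y$ be a set of disjoint triangles. Call three of them
\emph{$\rho$-isolated} in $Y$ if some point is within distance $\rho$ of these
three, and of no other triangle of $Y$. When all radii are equal, the union of
the expansions has complexity $O(|Y|^{2+\eps})$ \cite{AS00}. By the
Clarkson--Shor technique \cite{CS89}, the same bound holds for the number of
cells of their arrangement that lie in at most three expansions. After a slight
increase of $\rho$, each isolated triple has a cell of this kind to itself. So
$Y$ has $O(|Y|^{2+\eps})$ triples that are $\rho$-isolated.

Condition on the sorted radii $\rho_1\ge\dots\ge\rho_n$, breaking ties at
random, and let $T_i$ be the triangle that receives $\rho_i$. Then
$T_1,\dots,T_n$ is a uniformly random permutation. Suppose that the triple with
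indices $i<j<k$ is exposed. Its witness is within distance $\rho_i$ of $T_i$,
$T_j$ and $T_k$. It is farther than $\rho_l\ge\rho_i$ from $T_l$, for every
$l<i$. So the triple is $\rho_i$-isolated in $Y=\{T_1,\dots,T_i,T_j,T_k\}$.

Given the unordered set $Y$, the triple $\{T_i,T_j,T_k\}$ is uniform among the
$\binom{i+2}{3}$ triples of $Y$. The probability that it is $\rho_i$-isolated is
therefore $O(i^{\eps-1})$. Summing over $i$, $j$ and $k$ gives $O(n^{2+\eps})$.
\end{proof}

\end{document}
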